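\documentclass[a4paper]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\hub}{\mathsf{hub}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\ip}[1]{\langle b,#1\rangle}

\title{Constant Approximation Algorithm for Single-Commodity Buy-at-Bulk with Many Sources and Sinks via Strong Covering Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the single-commodity buy-at-bulk problem. The vertices of an undirected graph have supplies and demands of one good, with equal totals. Sending $x$ units over an edge of length $c_e$ costs $c_ef(x)$, where $f$ is concave, and we want the cheapest flow that meets the demands. The problem contains single-sink buy-at-bulk, Steiner forest and the transportation problem. To our knowledge, the best ratio known for it was the $O(\log n)$ given by tree embeddings.

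We give a deterministic constant-factor approximation. The algorithm does not need to know $f$: it finds one flow that is within a constant factor of optimal for all concave functions at once. This extends the single-sink guarantee of Goel and Post to arbitrary sources and sinks.

We follow the plan that Li used for capacitated lot-sizing. We pre-select what a fractional solution can pay for, and impose covering inequalities with truncated coefficients on the residual instances. Here the residual instances come from a laminar decomposition of the graph, and the inequalities are proved by truncating Lipschitz potentials.
\end{abstract}

\section{Introduction}

Network flows with concave costs go back to the work of Gilbert \cite{Gil67} and Zangwill \cite{Zan68} in the 1960s. They model economies of scale: one pipe of twice the capacity is cheaper than two pipes. The subject is called buy-at-bulk network design in the algorithms literature \cite{SCRS00,AA97}, and branched transport in analysis \cite{Xia03}.

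Two versions have been studied closely. If all flow goes to one sink, there is a constant approximation \cite{GMM09}. If each source has its own prescribed sink, there is none, under a standard complexity assumption \cite{And04}. Networks for water, gas or electricity lie between the two. They have many sources and many sinks, but any source may serve any sink, and opposite flows cancel.

In this paper we show that this intermediate version has a constant approximation. Our starting point is Li's algorithm for non-uniform capacitated lot-sizing \cite{Li17}. It commits to the orders with large LP values, and then tests a few strong covering inequalities on the residual instance. Either one of them is violated, or the residual instance is cheap. We develop inequalities and a rounding algorithm that play these roles for concave-cost flows.

\paragraph{Problem Definition}
We are given a connected undirected graph $G=(V,E)$ on $n$ vertices, rational lengths $c_e\ge0$, and \emph{charges} $b\in\Z^V$ with $\sum_vb_v=0$. Numbers are written in binary. Orient the edges arbitrarily. For $g\in\R^E$, let $(\partial g)_v$ be the flow leaving $v$ minus the flow entering $v$. We call $g$ a \emph{$b$-flow} if $\partial g=b$.

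A \emph{concave cost function} is a concave non-decreasing $f:\R_{\ge0}\to\R_{\ge0}$ with $f(0)=0$. The single-commodity buy-at-bulk problem asks for a $b$-flow minimizing
\[
\cost_f(g)=\sum_{e\in E}c_ef(|g_e|).
\]
We denote the optimum by $\opt_f$. The case $f(x)=\min\{x,M\}$ is the single-commodity \emph{rent-or-buy} problem, and for it we write $\cost_M$ and $\opt_M$.

\paragraph{Known Results}
On a tree the flow is forced. So the method of Awerbuch and Azar \cite{AA97}, with the embedding of \cite{FRT04}, gives an $O(\log n)$-approximation. We know of no better previous bound, even for rent-or-buy.

Several special cases are easier. For linear $f$ the problem is minimum-cost flow. If $f(x)=1$ for all $x>0$, it is the balanced point-to-point connection problem, which has a $2$-approximation \cite{GW95}. This case contains Steiner forest: give the $i$-th pair the charges $\pm2^i$. For a single sink, Guha et al.\ \cite{GMM09} gave the first constant approximation. Goel and Estrin \cite{GE05} asked for one single-sink solution that is good for all $f$, and Goel and Post \cite{GP12} obtained a tree with a constant ratio. For prescribed source--sink pairs, rent-or-buy has a constant approximation \cite{KGR02,GKPR07}. However, general $f$ is then hard to approximate within $\log^{1/4-\epsilon}n$, unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\mathrm{polylog}\,n})$ \cite{And04}.

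The closest recent work is by Zhao and Xiao. They gave constant approximations for point-to-point connection with surplus supply \cite{ZX26a}, for capacitated-cable facility location with hard facility capacities \cite{ZX26b}, and for buy-at-bulk facility location \cite{ZX26c}. The first two problems have a single type of cable. The third allows general $f$, but does not prescribe how much each facility receives.

\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given $(G,c,b)$, finds an integral $b$-flow $g$ such that $\cost_f(g)\le2^{42}\opt_f$ for every concave cost function $f$.
\end{theorem}

The constant is very large, and we have not tried to reduce it. At the loss of another factor $2$, the theorem covers all non-decreasing subadditive $f$ with $f(0)=0$, and thus any list of cable types. Indeed, for $y>0$ the concave function $\inf_{x>0}f(x)(1+y/x)$ lies between $f(y)$ and $2f(y)$. We do not treat instances whose supply exceeds their demand.

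In branched transport, the network may also branch at points that are not in the input. This changes the optimum by only a constant factor.

\begin{corollary}\label{cor:geo}
Suppose the charged points lie in a metric space, such as $\R^d$ for any $d$, and a network may use any finite set of further points of the space. The flow of Theorem~\ref{thm:main} on the complete graph of the charged points is an $O(1)$-approximation for every concave cost function.
\end{corollary}

We now outline the proof of Theorem~\ref{thm:main}. Since there is only one commodity, flows can be subtracted from each other and rounded. This lets us combine rent-or-buy solutions for different values of $M$ into one flow. So the main task is rent-or-buy: buy a set $F$ of edges, and pay the linear transport cost in the graph where $F$ is free.

The difficulty is to bound this transport cost. We do not know which source serves which sink, so we cannot charge pairs one by one. Bounding each distance scale separately would lose a logarithmic factor.

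Our relaxation has one variable $z_e$ per edge. Given $z$, we grow clusters from the balls in which the cost of $z$ is comparable to the radius, and connect the centers within each cluster. These are the pre-selected edges. A cluster is closed when it has a boundary of small $z$-value. The closed clusters form a laminar family, and each of them gives a residual instance whose root contains its connected centers. Away from the root, $z$ spends little in every ball.

Our covering inequalities then leave two possibilities. If some ball away from the root has a large local transport cost, then every solution spends much in the densest such ball, and $z$ is cut off. If no ball does, then bought edges save at most a constant times their price. In that case the transport cost itself is a lower bound, up to a constant.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations}
We assume $b\ne0$. After contracting edges of length $0$ and scaling, we also assume $c_e\ge64$ for all $e$. We write $b(S)=\sum_{v\in S}b_v$, and similarly for other vectors, and we let $c\cdot z=\sum_ec_ez_e$. The set of edges with exactly one end in $S$ is $\delta(S)$. A \emph{power of two} is one of $1,2,4,\dots$, and $x^+=\max\{x,0\}$.

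A function $\phi$ is \emph{$L$-Lipschitz} for a distance $d$ if $|\phi(u)-\phi(v)|\le Ld(u,v)$ for all $u,v$. Let $\ip\phi=\sum_vb_v\phi(v)$. For $F\subseteq E$, let $d_F$ be the distance in $G$ when the edges of $F$ have length $0$. By LP duality,
\begin{equation}\label{eq:dual}
W_F:=\min\Big\{\sum_{e\notin F}c_e|g_e|:\partial g=b\Big\}=\max\{\ip\phi:\phi\text{ is $1$-Lipschitz for }d_F\}.
\end{equation}

\paragraph{Knapsack Covering Inequalities}
Suppose $y\in\{0,1\}^T$ must satisfy $\sum_sC_sy_s\ge R$. For a pre-selected set $S$ with $R'=R-C(S)>0$, Carr et al.\ \cite{CFLP00} use the inequality $\sum_{s\notin S}\min\{C_s,R'\}y_s\ge R'$. Li \cite{Li17} extends it to a setting where the pre-selected orders must stay in the residual instance, because it is not known which demands they serve. The root of our residual instances plays the same role, and we truncate lengths where these papers truncate capacities.

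As in both papers, we do not solve our relaxation. The rounding algorithm either succeeds or finds a violated inequality, and it serves as the oracle of the ellipsoid method.

\paragraph{Residual Instances}
A \emph{residual instance} $I$ consists of a partition of $V$ into \emph{nodes}, a \emph{root} node $o$, and a length $\ell_e\ge64$ for each edge in the set $E(I)$ of edges joining different nodes. Node $p$ has charge $b(p)$. Let $d$ be the $\ell$-distance between nodes, and define
\[
W(I)=\max\{\ip\phi:\phi\text{ is $1$-Lipschitz for }d\},\qquad
\vol_z(I)=\sum_{e\in E(I)}\ell_ez_e .
\]
A \emph{remote ball} is a pair $(v,r)$, where $v$ is a node, $r$ is a power of two, and $64r\le d(v,o)$. Let $E(v,r)$ be the set of edges of $I$ with an end at distance less than $r$ from $v$. The volume of the ball counts each such edge with its effective length:
\[
\vol_z(v,r)=\sum_{e\in E(v,r)}\min\{\ell_e,r\}\,z_e .
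\]
Theorem~\ref{thm:main} rests on the following two results.

\begin{theorem}[\bf Main Theorem for the Decomposition]\label{thm:dec}
Given a rational $z\in\R^E_{\ge0}$, we can find in polynomial time a set $F\subseteq E$ and a list $\mathcal I$ of residual instances such that
\begin{enumerate}
\item[(a)] $c(F)\le2^{31}\,c\cdot z$;
\item[(b)] $\sum_{I\in\mathcal I}\vol_z(I)\le2^{13}\,c\cdot z$;
\item[(c)] $W_F\le\sum_{I\in\mathcal I}W(I)$;
\item[(d)] $\vol_z(v,r)<r/144$ for every remote ball $(v,r)$ of every $I\in\mathcal I$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\bf Main Theorem for Rent-or-Buy]\label{thm:rob}
Given an integer $M\ge1$, we can find in polynomial time a $b$-flow $g$ with $\cost_M(g)\le2^{34}\opt_M$.
\end{theorem}

\paragraph{Organization}
Section~\ref{sec:rob} introduces the covering inequalities and derives Theorem~\ref{thm:rob} from Theorem~\ref{thm:dec}. Section~\ref{sec:dec} proves Theorem~\ref{thm:dec}. Appendix~\ref{sec:red} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:rob}, and Appendix~\ref{sec:omit} proves Corollary~\ref{cor:geo}.

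\section{Approximation Algorithm for Single-Commodity Rent-or-Buy}\label{sec:rob}

In this section we divide the charges by $M$, so that they are rational and $M=1$. For a $b$-flow $g$, let $z^g_e=\min\{1,|g_e|\}$. Then $\cost_1(g)=c\cdot z^g$. An inequality is \emph{valid} if $z^g$ satisfies it for every $b$-flow $g$.

Fix a residual instance $I$. For a node $v$ and a real $s>0$, define the \emph{cone} $\gamma_{v,s}(p)=(s-d(v,p))^+$ and the local transport cost
\[
\beta(v,s)=\max\big\{|\ip\psi|:\psi\text{ is $1$-Lipschitz},\ 0\le\psi\le\gamma_{v,s}\big\}.
\]
The \emph{density} $\kappa(I)$ is the maximum of $\beta(v,r)/r$ over the remote balls, or $0$ if there are none. A remote ball attaining the maximum is \emph{densest}. There are polynomially many remote balls, and each value of $\beta$ is given by two linear programs. So $\kappa(I)$ and a densest ball can be computed efficiently.

Our relaxation minimizes $c\cdot z$ over $z\ge0$, subject to
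\begin{align}
\vol_z(v,r)&\ge r/144 &&\text{for every $I$ with $\kappa(I)>1$ and every densest ball $(v,r)$ of $I$},\label{eq:local}\\
\vol_z(I)&\ge2^{-17}W(I) &&\text{for every $I$ with $\kappa(I)\le1$}.\label{eq:global}
\end{align}

To prove validity, we flatten a potential along the edges that a solution buys, and split the resulting error into local pieces. This is a discrete form of Lipschitz truncation (see \cite{AF84}), combined with Vitali's covering argument.

\begin{lemma}\label{lem:trunc}
Let $\phi\ge0$ be $1$-Lipschitz on the nodes of $I$, and let $a_e=\min\{\ell_e,\max\{\phi(p),\phi(q)\}\}$ for each edge $e=pq$ of $I$. Let $g$ be a $b$-flow and $O=\{e\in E(I):|g_e|\ge1\}$. Then there are nodes $v_i$ and numbers $0<s_i\le\phi(v_i)$ such that $\sum_is_i\le4a(O)$ and
\[
|\ip\phi|\le2\sum_{e\in E(I)\setminus O}a_ez^g_e+6\sum_i\beta(v_i,3s_i).
\]
\end{lemma}

\begin{proof}
Let $d'$ be the distance in $I$ when the edges of $O$ have length $0$. Define
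\[
\phi'(v)=\min_w\{\phi(w)+2d'(v,w)\},\qquad\psi=\phi-\phi'.
\]
Then $0\le\phi'\le\phi$, and $\phi'$ is $2$-Lipschitz for $d'$. So $\phi'$ does not change along an edge of $O$, and it changes by at most $2a_e$ along any other edge $e$. Since $\partial g=b$,
\begin{equation}\label{eq:flat}
|\ip{\phi'}|\le\sum_{e=pq\in E(I)}|g_e|\,|\phi'(p)-\phi'(q)|\le2\sum_{e\in E(I)\setminus O}a_ez^g_e .
\end{equation}

Consider a node $v$ with $\psi(v)>0$. Let $w$ attain the minimum in $\phi'(v)$, and put $s_v=\phi(v)-\phi(w)$. Then $\psi(v)=s_v-2d'(v,w)$, and therefore
\[
\psi(v)\le s_v\le\min\{\phi(v),d(v,w)\},\qquad d'(v,w)<s_v/2 .
\]
Along a simple $d'$-shortest path from $v$ to $w$, the cone $\gamma_{v,s_v}$ falls from $s_v$ to $0$. The edges outside $O$ account for less than half of this fall. Hence
\begin{equation}\label{eq:fall}
\sum_{e=pq\in O}|\gamma_{v,s_v}(p)-\gamma_{v,s_v}(q)|\ge s_v/2 .
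\end{equation}
The cone is $1$-Lipschitz and lies between $0$ and $\phi$, so the term for $e$ is at most $a_e$.

Scan these nodes in non-increasing order of $s_v$. Select $v$ if the support of $\gamma_{v,s_v}$ is disjoint from the supports of the cones selected before. Let $v_1,\dots,v_k$ be the selected nodes, and $s_i=s_{v_i}$. Each edge contributes to \eqref{eq:fall} for at most two of them. Thus $\sum_is_i\le4a(O)$.

If $\psi(v)>0$, then some $i$ has $s_i\ge s_v$ and $d(v,v_i)\le2s_i$. For this $i$ we have $\gamma_{v_i,3s_i}(v)\ge s_i\ge\psi(v)$. Let $\mu_0=0$ and $\mu_i=\max\{\mu_{i-1},\gamma_{v_i,3s_i}\}$. We have just shown that $\psi\le\mu_k$. So $\psi$ is the sum of the functions
\[
\psi_i=\min\{\psi,\mu_i\}-\min\{\psi,\mu_{i-1}\},\qquad i=1,\dots,k .
\]
They satisfy $0\le\psi_i\le\mu_i-\mu_{i-1}\le\gamma_{v_i,3s_i}$. As $\psi$ is $3$-Lipschitz, $\psi_i$ is $6$-Lipschitz. Therefore $|\ip{\psi_i}|\le6\beta(v_i,3s_i)$. Adding these bounds to \eqref{eq:flat} proves the lemma.
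\end{proof}

\begin{lemma}\label{lem:valid}
Inequalities \eqref{eq:local} and \eqref{eq:global} are valid.
\end{lemma}

\begin{proof}
Fix $I$ and a $b$-flow $g$, and let $\kappa=\kappa(I)$. We first claim that
\[
\beta(v,3s)\le6\kappa s\qquad\text{whenever }0<s\le d(v,o)/384 .
\]
If $3s>1$, take the power of two $r\in[3s,6s)$. The ball $(v,r)$ is remote, so $\beta(v,3s)\le\beta(v,r)\le6\kappa s$. Now let $3s\le1$. All lengths are at least $64$, so $(v,1)$ is remote and $\beta(v,3s)=3s|b(v)|=3s\beta(v,1)\le3\kappa s$. This proves the claim.

Consequently, if the pairs in Lemma~\ref{lem:trunc} all satisfy $s_i\le d(v_i,o)/384$, then
\begin{equation}\label{eq:both}
|\ip\phi|\le2\sum_{e\in E(I)\setminus O}a_ez^g_e+144\kappa\,a(O)\le144\max\{1,\kappa\}\sum_{e\in E(I)}a_ez^g_e .
\end{equation}

Suppose $\kappa>1$. Let $(v,r)$ be a densest ball, and let $\phi$ attain $\beta(v,r)=\kappa r$. Since $\phi\le\gamma_{v,r}$, we have $\sum_ea_ez^g_e\le\vol_{z^g}(v,r)$. Assume that this volume is less than $r/144$. Then $s_i\le4a(O)<r/36$ for all $i$. Also $\phi(v_i)>0$, so $d(v,v_i)<r$ and $d(v_i,o)>63r$. Hence \eqref{eq:both} applies. It gives $\kappa r<\kappa r$, a contradiction. So \eqref{eq:local} holds.

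Suppose $\kappa\le1$. Let $\phi^*$ attain $W(I)$. Since $b(V)=0$, we may assume $\phi^*(o)=0$. One of the functions $(\phi^*)^+/384$ and $(-\phi^*)^+/384$, say $\phi$, has $|\ip\phi|\ge W(I)/768$. For this function $s_i\le\phi(v_i)\le d(v_i,o)/384$. By \eqref{eq:both},
\[
W(I)\le768\cdot144\,\vol_{z^g}(I)\le2^{17}\vol_{z^g}(I).\qedhere
\]
\end{proof}

\paragraph{Rounding a Fractional Solution}
Given $z\ge0$, compute $F$ and $\mathcal I$ by Theorem~\ref{thm:dec}. If some $I\in\mathcal I$ has $\kappa(I)>1$, then by (d) the vector $z$ violates \eqref{eq:local} at a densest ball, and we return this inequality. Otherwise we test \eqref{eq:global} for every $I\in\mathcal I$, and return it if it fails. If all tests pass, we return a flow $g$ attaining $W_F$. By (a), (b) and (c),
\[
\cost_1(g)\le c(F)+W_F\le\big(2^{31}+2^{17}\cdot2^{13}\big)\,c\cdot z\le2^{32}\,c\cdot z .
\]

Let $g^*$ be an optimal flow. Its cost $\opt_1$ lies in $[1/M,c(E)]$. So polynomially many guesses suffice to find a value $\Gamma\in[2\opt_1,4\opt_1)$. Run the ellipsoid method on $\{z\in[0,2]^E:c\cdot z\le\Gamma\}$, with the rounding algorithm as the oracle. The returned inequalities are valid and have non-negative coefficients, so none of them cuts the cube $z^{g^*}+[0,\opt_1/c(E)]^E$. This cube lies in the search region. Hence after polynomially many steps the oracle must return a flow, of cost at most $2^{32}\Gamma\le2^{34}\opt_1$. We give every guess this number of steps and output the cheapest flow found. This proves Theorem~\ref{thm:rob}.

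\section{Laminar Decomposition via Region Growing}\label{sec:dec}

This section proves Theorem~\ref{thm:dec}. The algorithm combines moat growing \cite{AKR95,GW95} with region growing \cite{GVY96}. Fix $z$, and let $\theta=2^{-15}$.

We maintain a set $F$ of bought edges and a partition of $V$ into nodes. Each node $p$ has a vertex $\hub(p)\in p$ and a \emph{toll} $\tau_p$, which bounds the $d_F$-distance from its vertices to its hub. Initially $F=\emptyset$, and the nodes are singletons with toll $0$.

Let $H$ be the multigraph obtained by contracting the nodes and deleting loops. We measure its edges in two ways. The distance $\dist$ uses the lengths $c_e$ and ignores tolls. The length of $e=pq$ with tolls is
\[
\ell_e=c_e+\tau_p+\tau_q\ \ge\ d_F(\hub(p),\hub(q)).
\]
To \emph{buy} a path $P$ of $H$ is to add to $F$, for each edge $pq$ of $P$, a $d_F$-shortest path between $\hub(p)$ and $\hub(q)$. This increases $c(F)$ by at most $\ell(P)$.

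We also maintain disjoint sets of nodes called \emph{clusters}. A node in no cluster is \emph{free}. Each cluster has a non-empty subset called its \emph{core}, and $F$ connects the hubs of the core nodes. The \emph{height} $\hgt(p)$ of a node in a cluster is $\tau_p$ plus the least $\ell$-length of a path inside the cluster from $p$ to the core. Such a path is a \emph{core path} of $p$. For a set $Q$ of nodes, let $Q_t=\{p:\dist(Q,p)\le t\}$.

The algorithm runs one phase for each $r=1,2,4,\dots$, up to the first power of two that is at least $c(E)$. The graph $H$ changes only between phases. In phase $r$, the \emph{weight} of a set $E'$ of edges together with a set $X$ of nodes is
\[
\omega(E',X)=\frac1\theta\sum_{e\in E'}\min\{c_e,r\}\,z_e+\frac{\tau(X)}{128}.
\]
We use the following procedure, always with $t\le4r$ and with all nodes of $Q_t\setminus Q$ free.

\medskip\noindent
\textbf{Procedure} \textsf{grow}$(Q,t)$. Let $Q^{\rm old}=Q$, and add the nodes of $Q_t\setminus Q$ to $Q$. Handle the added nodes $v$ one at a time, skipping those that are already in the core. Follow a $\dist$-shortest path from $v$ to $Q^{\rm old}$, up to the first node $w$ that is in $Q^{\rm old}$ or in the core. Call this part $P$. If the nodes of $P-w$ have total toll more than $r$, buy $P$ and a core path of $w$, and add the nodes of $P-w$ to the core.

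\medskip\noindent
\textbf{Phase} $r$.
\begin{enumerate}
\item \emph{Seeding.} For a node $u$, let $N(u)=\{p:\dist(u,p)\le2r\}$, and let $E(u)$ be the set of edges of $H$ with an end in $N(u)$. While there is a node $u$ such that all nodes of $N(u)$ are free and $\omega(E(u),N(u))\ge r$, create the cluster $Q=\{u\}$ with core $\{u\}$ and call \textsf{grow}$(Q,2r)$. If this is the last phase and there is still no cluster, do the same for an arbitrary node $u$; we call this cluster \emph{forced}.

\item \emph{Merging.} While two clusters are within $\dist$ at most $10r$, take a closest pair and a shortest path $P$ between them. The inner nodes of $P$ are free. Buy $P$ and core paths of its two ends. Unite the two clusters and their cores, and add the inner nodes of $P$ to both the cluster and the core.

\item \emph{Closing.} For each cluster $Q$, call $t\in[2r,3r]$ \emph{good} if
\[
z(\delta(Q_t))\le\theta\qquad\text{and}\qquad\dist(Q,p)>t+\tau_p/128\ \text{ for all }p\notin Q_t .
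\]
If a good $t$ exists, call \textsf{grow}$(Q,t)$ and \emph{close} the cluster. Otherwise call \textsf{grow}$(Q,4r)$; we say that the cluster \emph{survives}.
\end{enumerate}
At the end of the phase, each closed cluster is replaced by one new free node $S$, the union of its nodes. These nodes are the \emph{children} of $S$. We set $\tau_S=32r$, and $\hub(S)$ is the hub of any core child. A node may have just one child, and we treat the two as distinct.

After Step 2, the sets $Q_{4r}$ are disjoint, so the clusters do not interact in Step 3. It suffices there to test $t=2r$ and the values $\dist(Q,p)$. Thus the algorithm takes polynomial time. In the last phase, all nodes end up in one cluster, which is closed. We call the resulting node $V$ the \emph{top node}.

\begin{observation}\label{obs:inv}
Throughout phase $r$, all tolls are at most $16r$ and all heights are at most $32r$. Every node $p$ satisfies $d_F(x,\hub(p))\le\tau_p$ for all $x\in p$. If $\tau_p>0$, then $z(\delta(p))\le\theta$.
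\end{observation}

\begin{proof}
By induction, tolls and heights are at most $16r$ when the phase starts. Heights never increase, and the height of a core node is its toll. If \textsf{grow} handles $v$ and does not put it in the core, then
\[
\hgt(v)\le c(P)+2\tau(P-w)+\hgt(w)\le6r+\hgt(w).
\]
Here $w$ is an old node or a core node. So heights are at most $22r$ after Steps 1 and 2, and at most $28r$ after Step 3. If $p$ is a child of a new node $S$ and $x\in p$, then $d_F(x,\hub(S))\le\hgt(p)\le\tau_S$. The last statement holds because a cluster is closed only at a good $t$.
\end{proof}

For each node $S$ created by the algorithm, we put a residual instance $I_S$ in $\mathcal I$. Its root $o$ is the union of $V\setminus S$ and the core children of $S$. Its other nodes are the remaining children. An edge of $I_S$ between two children $p,q$ keeps the length $c_e+\tau_p+\tau_q$. An edge of $I_S$ in $\delta(S)$ gets the length $2\tau_S$. All these lengths are at least $64$.

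We now verify the four properties. The first lemma shows that tolls, although they help to create later tolls, have a bounded sum.

\begin{lemma}\label{lem:cost}
Properties (a) and (b) hold.
\end{lemma}

\begin{proof}
An \emph{event} is the creation of an unforced cluster in Step 1, or the survival of a cluster in Step 3. Let $\Lambda$ be the sum, over all events, of the value $r$ of their phase. Let $T$ be the total toll of all nodes other than the top node.

We charge each event to a pair $(E',X)$ with $\omega(E',X)\ge r$. For a creation, the pair is $(E(u),N(u))$. For the survival of $Q$, let $E'$ be the union of the sets $\delta(Q_t)$ over $t\in[2r,3r]$, and let $X=Q_{4r}\setminus Q$. An edge $e$ lies in $\delta(Q_t)$ for a set of such $t$ of measure at most $\min\{c_e,r\}$. So the first condition for being good fails on a set of measure at most $\theta^{-1}\sum_{e\in E'}\min\{c_e,r\}z_e$. A node $p$ violates the second condition on a set of measure at most $\tau_p/128\le r$, and only if $p\in X$. No $t$ is good, so $\omega(E',X)\ge r$.

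A node is charged at most once, namely when it stops being free. An edge $e$ is charged at most four times in a phase: at most twice in Step 1 and twice in Step 3. The phases with $r<c_e$ therefore charge it less than $8c_ez_e/\theta$ in total. If it is charged in a phase with $r\ge c_e$, then after Step 3 both its ends are in the same cluster, and no later phase charges it. Hence
\[
\Lambda\le12\,c\cdot z/\theta+T/128 .
\]

Let $n_r$ be the number of unforced clusters after Step 1 of phase $r$. Each was created in phase $r$ or survived phase $r/2$, so $\sum_rrn_r\le2\Lambda$. Every node counted in $T$ that has positive toll comes from closing an unforced cluster. Thus $T\le32\sum_rrn_r\le64\Lambda$. It follows that
\[
\Lambda\le24\,c\cdot z/\theta,\qquad T\le1536\,c\cdot z/\theta .
\]

A purchase in \textsf{grow} costs at most $c(P)+2\tau(P-w)+\hgt(w)\le38\,\tau(P-w)$, because $\tau(P-w)>r$. A merge costs at most $74r$ plus twice the toll of the inner nodes of its path. In both cases the nodes whose tolls we used join a core, and a node joins a core only once. Phase $r$ has at most $n_r$ merges. So
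\[
c(F)\le38T+148\Lambda\le2580\Lambda\le2^{31}\,c\cdot z .
\]

For (b), note that each edge of $G$ joins two children of exactly one node. A node $p$ other than the top node contributes at most $\tau_pz(\delta(p))$ to the volume of its parent's instance through its toll. The edges of $\delta(p)$ contribute at most $2\tau_pz(\delta(p))$ to the volume of its own instance. The top node has no boundary edges. Therefore
\[
\sum_S\vol_z(I_S)\le c\cdot z+3\theta T\le2^{13}\,c\cdot z .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:glue}
Property (c) holds.
\end{lemma}

\begin{proof}
Let $\phi$ attain the maximum in \eqref{eq:dual} for the final $F$. For a child $p$ of $S$, put $\phi_S(p)=\phi(\hub(p))-\phi(\hub(S))$. This is $0$ for core children. So setting $\phi_S(o)=0$ defines a function on the nodes of $I_S$.

Along an edge $e$ between two children, $\phi_S$ changes by at most $\ell_e$. Along an edge of $\delta(S)$, it changes by at most $\tau_S$, by Observation~\ref{obs:inv}. So $\phi_S$ is $1$-Lipschitz in $I_S$, and
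\[
W(I_S)\ge\ip{\phi_S}=\sum_{p\text{ child of }S}b(p)\,\phi(\hub(p))-b(S)\,\phi(\hub(S)).
\]
The sum of the right sides over all $S$ telescopes. Since $b(V)=0$, it equals $\ip\phi=W_F$.
\end{proof}

\begin{lemma}\label{lem:light}
Property (d) holds.
\end{lemma}

\begin{proof}
Let $(v,r)$ be a remote ball of $I_S$, and let $B=\{p:d(v,p)<r\}$. Suppose $v$ joined a cluster in phase $r_v$. By Observation~\ref{obs:inv}, $64r\le d(v,o)\le32r_v$. So phase $r$ comes before phase $r_v$, and before the phase in which $S$ is closed.

If $\tau_v\ge r$, then every edge of $I_S$ at $v$ has length at least $r$. In this case $B=\{v\}$ and $\vol_z(v,r)\le r\,z(\delta(v))\le\theta r$.

Now let $\tau_v<r$. Call a child of $S$ \emph{late} if it was created at the end of phase $r$ or later. A late child has toll at least $32r$, and every other child is a node of $H$ during phase $r$. The shortest paths from $v$ to the nodes of $B$ avoid $o$, so every node on them has toll less than $r$. Thus they are paths of $H$ in phase $r$, and $B\subseteq N(v)$. Here and below, $N(v)$ and $E(v)$ refer to phase $r$.

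The node $v$ stayed free throughout phase $r$. So at the end of Step 1 no cluster met $N(v)$, since otherwise Step 2 or Step 3 would have added $v$ to a cluster. As $v$ was not chosen in Step 1, we have $\omega(E(v),N(v))<r$. In particular,
\begin{equation}\label{eq:notseed}
\sum_{e\in E(v)}\min\{c_e,r\}\,z_e<\theta r,\qquad\tau(N(v))<128r .
\end{equation}

We claim that at most five late children contain a node of $N(v)$. Contraction does not increase $\dist$, so any two of them are within distance $4r$ in every phase from $r$ on. Two clusters closed in the same phase $r'\ge r$ are more than $10r'-6r'\ge4r$ apart in that phase. So these children come from different phases. Let $q$ be the last of them, and let $q'$ be another one, from phase $r'$. When $q$ was closed, $q'$ was a node outside it. By the second condition for being good, their distance was more than $\tau_{q'}/128=r'/4$. Hence $r'<16r$, which leaves four values for $r'$. This proves the claim.

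Every edge $e\in E(v,r)$ has an end $p\in B$, and so belongs to $E(v)$. If $c_e\ge r$, then $\min\{\ell_e,r\}\le\min\{c_e,r\}$. If $c_e<r$, then in phase $r$ its other end lies in a node of $N(v)$, and there are three cases.
\begin{itemize}
\item The edge is in $\delta(S)$. These edges contribute at most $\theta r$ to the volume.
\item The other end is in a late child. By the claim, these edges contribute at most $5\theta r$.
\item The other end is a child $q\in N(v)$. Then $\ell_e=\min\{c_e,r\}+\tau_p+\tau_q$. Over all these edges, the toll terms contribute at most $\sum_{p\in N(v)}\tau_pz(\delta(p))\le128\theta r$.
\end{itemize}
By \eqref{eq:notseed}, the terms $\min\{c_e,r\}$ contribute less than $\theta r$ altogether. So $\vol_z(v,r)\le135\theta r<r/144$.
\end{proof}

Lemmas~\ref{lem:cost}, \ref{lem:glue} and \ref{lem:light} together prove Theorem~\ref{thm:dec}.

\appendix
\section{Reduction of Buy-at-Bulk to Rent-or-Buy}\label{sec:red}

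Here the charges are integers again. Let $D=\sum_vb_v^+$ and $\|g\|=\sum_ec_e|g_e|$. Cancelling the directed cycles of a $b$-flow increases no $|g_e|$, and afterwards $|g_e|\le D$ for all $e$.

Apply Theorem~\ref{thm:rob} for each power of two $M<2D$, and cancel cycles. For any $M>0$, let $A(M)$ be the least $\cost_M$ among the resulting flows. Then $A(M)$ is positive and non-decreasing, $A(M)/M$ is non-increasing, and $A(M)=A(D)$ for $M\ge D$.

In the next lemma we keep a geometrically separated subsequence of the solutions, as Goel and Post \cite{GP12} do. They join the solutions by light approximate shortest-path trees. We join them by rounding differences of flows, which needs no common sink.

\begin{lemma}\label{lem:combine}
We can efficiently find an integral $b$-flow $g$ such that $\cost_M(g)\le84A(M)$ for every power of two $M$.
\end{lemma}

\begin{proof}
Let $M_0=1$, and write $A_k=A(M_k)$. As long as $2A_k\le A(D)$, let $M_{k+1}$ be the least power of two $M$ satisfying
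\begin{equation}\label{eq:break}
A(M)\ge2A_k\qquad\text{and}\qquad\frac{A(M)}M\le\frac{A_k}{2M_k}.
\end{equation}
Let $m$ be the last index, so $A(D)<2A_m$. Put $A_{m+1}=2A_m$.

For $0\le k<m$, let $u_k$ be the largest power of two that is at most $M_kA_{k+1}/A_k$. By \eqref{eq:break}, $M_k\le u_k\le M_{k+1}$. Take a flow attaining $A_k$, and round each entry toward zero to a multiple of $u_k$. Let $h^k$ be the flow minus its rounding. Then $\partial h^k-b\in u_k\Z^V$, $\cost_{M_k}(h^k)\le A_k$, and $\|h^k\|\le(u_k/M_k)A_k\le A_{k+1}$.

Let $h^m$ be a flow attaining $A(D)$, and put $h^{-1}=0$ and $u_{-1}=1$. For all $0\le k\le m$ we now have
\[
\partial(h^k-h^{k-1})\in u_{k-1}\Z^V,\qquad\cost_{M_k}(h^k)\le2A_k,\qquad\|h^k\|\le A_{k+1}.
\]
Consider the vectors $y$ with $\partial y=\partial(h^k-h^{k-1})$ whose entries lie between the multiples of $u_{k-1}$ just below and just above those of $h^k-h^{k-1}$. By flow integrality, the vertices of this polytope lie in $u_{k-1}\Z^E$. The function $\cost_{M_k}$ is linear on the polytope, because $u_{k-1}$ divides $M_k$. Let $y^k$ be a vertex minimizing it. Then
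\[
\cost_{M_k}(y^k)\le\cost_{M_k}(h^k)+\|h^{k-1}\|\le3A_k .
\]
So the support of $y^k$ has length $\sigma_k\le3A_k/u_{k-1}$. For $k\ge1$ this is at most $6A_{k-1}/M_{k-1}$. Moreover,
\[
\|y^k\|\le\|h^k\|+\|h^{k-1}\|+u_{k-1}\sigma_k\le A_{k+1}+4A_k\le3A_{k+1}.
\]

Let $g=\sum_{k=0}^my^k$. This is an integral vector with $\partial g=\partial h^m=b$. By subadditivity and \eqref{eq:break}, for every $j\le m$,
\[
\cost_{M_j}(g)\le\sum_{k<j}\|y^k\|+\cost_{M_j}(y^j)+M_j\sum_{k>j}\sigma_k\le(6+3+12)A_j=21A_j .
\]
Also $\|g\|\le6A_{m+1}=12A_m$, which proves the lemma for $M\ge M_m$.

Finally, let $M_j\le M\le M'=M_{j+1}/2$. The value $M'$ fails one of the two conditions in \eqref{eq:break} for $k=j$. If $A(M')<2A_j$, then $A_{j+1}\le2A(M')<4A(M)$, and $\cost_M(g)\le21A_{j+1}\le84A(M)$. Otherwise $A(M)/M\ge A(M')/M'>A_j/(2M_j)$, and $\cost_M(g)\le(M/M_j)\cdot21A_j\le42A(M)$.
\end{proof}

We output the flow $g$ of Lemma~\ref{lem:combine}, after cancelling cycles. For an integer $M\in[1,D]$, let $M'$ be the power of two in $[M,2M)$. Then
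\begin{equation}\label{eq:allM}
\cost_M(g)\le\cost_{M'}(g)\le84\cdot2^{34}\,\opt_{M'}\le2^{42}\,\opt_M .
\end{equation}

Now let $f$ be a concave cost function. Once the direction of each edge is fixed, the $b$-flows with entries of absolute value at most $D$ form an integral polytope, and $\cost_f$ is concave on it. So there is an optimal flow $g^*$ that is integral and has no directed cycles.

Put $\Delta_M=f(M)-f(M-1)$ for $1\le M\le D$, and $\Delta_{D+1}=0$. The numbers $\lambda_M=\Delta_M-\Delta_{M+1}$ are non-negative, and $f(x)=\sum_{M=1}^D\lambda_M\min\{x,M\}$ for every integer $x\in[0,D]$. By \eqref{eq:allM},
\begin{equation}\label{eq:final}
\cost_f(g)=\sum_M\lambda_M\cost_M(g)\le2^{42}\sum_M\lambda_M\cost_M(g^*)=2^{42}\,\opt_f .
\end{equation}
This proves Theorem~\ref{thm:main}.

\section{Omitted Proofs}\label{sec:omit}

\subsection{Proof of Corollary~\ref{cor:geo}}

We use the following bound from the sample-and-augment analysis of Gupta et al.\ \cite{GKPR07}. Take any graph, any list of vertex pairs $(s_i,t_i)$, and any integer $M\ge1$. Sample each pair independently with probability $1/M$, and let $L$ be the expected length of a shortest forest connecting every sampled pair. Then some edge set $F$ satisfies
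\[
Mc(F)+\sum_id_F(s_i,t_i)=O(ML).
\]

Let $G$ be the complete graph on the charged points, and let $g$ be our flow on $G$. Fix $f$ and any finite network in the metric space. As in Appendix~\ref{sec:red}, this network has an optimal flow $g^*$ that is integral and has no directed cycles. Decompose $g^*$ into $D$ unit paths, and let $(s_i,t_i)$ be their endpoints.

Sample the paths with probability $1/M$. An edge $e$ lies on a sampled path with probability at most $\min\{1,|g^*_e|/M\}$. So the union of the sampled paths has expected length at most $\cost_M(g^*)/M$. Doubling and shortcutting each of its components gives a forest in $G$ that connects the sampled pairs. Hence $L\le2\cost_M(g^*)/M$ in $G$.

Routing each pair along a $d_F$-shortest path now shows that the optimum in $G$ satisfies $\opt_M=O(\cost_M(g^*))$. By \eqref{eq:allM}, $\cost_M(g)=O(\cost_M(g^*))$ for all integers $M\in[1,D]$. Summing with the weights $\lambda_M$, as in \eqref{eq:final}, gives $\cost_f(g)=O(\cost_f(g^*))$. \qed

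\end{document}
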